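\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}\ }

\begin{document}

\title{Supporting open books for arbitrary Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be a smooth contact form on a closed connected three-manifold,
with no nondegeneracy assumption. We prove that $\lambda$ itself, and not just
some contact form with the same kernel, is supported by an open book. That is,
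the Reeb flow has an embedded global surface of section whose boundary consists
of positively oriented closed orbits. The only possible exceptions are the
forms with exactly two closed orbits, and these are supported by rational open
books.

Thus, away from a link of closed orbits, every three-dimensional Reeb flow is
the gradient flow of a circle-valued function with no critical points. The
proof combines two existence theorems from Seiberg--Witten theory with surface
dynamics and a continuous linking form on invariant measures.
\end{abstract}

\maketitle

\section{Introduction}

A flow on a three-manifold is much easier to study when it increases some
circle-valued function. Hutchings and Lee \cite{HL} used such functions to
express Turaev torsion, and conjecturally the Seiberg--Witten invariant, as a
count of closed orbits and flow lines. The Floer-theoretic form of this relation
is now a theorem for suspensions of area-preserving maps \cite{LT}, where the
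function has no critical points, and also for Reeb flows \cite{T2}.

By Stokes' theorem, a Reeb flow on a closed manifold never increases a
circle-valued function. It may do so once some closed orbits are removed, and
Giroux \cite{Gi} showed that every contact structure admits \emph{some} contact
form for which this happens, with the removed orbits forming the binding of an
open book. This says little about the dynamics of a given contact form. Colin,
Dehornoy and Rechtman \cite{CDR} asked whether every Reeb vector field is adapted
to a (rational) open book. We show that the answer is yes, in the full sense of
Giroux: the binding is positively oriented and, with one necessary exception,
the pages are embedded.

We first state the result precisely and compare it with earlier work.
Section~\ref{sec:background} collects background. In section~\ref{sec:fibration}
we construct a transverse fibration with no control on its boundary, and in
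section~\ref{sec:homology} we use it to study the homology classes of closed
orbits. The main theorem is proved in section~\ref{sec:proof}.

\subsection{Statement of results}

Throughout, $Y$ is a closed connected three-manifold and $\lambda$ is a smooth
contact form on $Y$, with Reeb vector field $R$ and flow $\psi^t$. A
\emph{closed orbit} is always simple.

If $L$ is a finite set of closed orbits, let $Y_L$ be the compact manifold
obtained by replacing each $\gamma\in L$ with the torus $\T_\gamma$ of its normal
directions. The flow lifts smoothly to $Y_L$. The fibres of
$\T_\gamma\to\gamma$ are the \emph{meridians}. We orient them as boundaries of
transverse discs on which $d\lambda>0$, and denote their homology class by
$m_\gamma$.

\begin{definition}
A \emph{rational open book supporting $\lambda$} consists of a finite set $L$ of
closed orbits, the \emph{binding}, and a smooth map $f\colon Y_L\to S^1$ such
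that
\begin{itemize}
\item[(a)] $df(R)>0$ on all of $Y_L$;
\item[(b)] $f$ restricts to an orientation-preserving covering on each meridian.
\end{itemize}
It is an \emph{open book} if all the coverings in (b) have degree one.
\end{definition}

The fibres of $f$ are the \emph{pages}. For an open book, each page is a smoothly
embedded compact surface in $Y$. The form $d\lambda$ is positive on its interior,
its oriented boundary is $L$ oriented by the flow, and every other flow line
returns to it in uniformly bounded time.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\lambda$ be any contact form on a closed connected three-manifold.
\begin{itemize}
\item[(a)] Unless $\lambda$ has exactly two closed orbits, it is supported by an
open book.
\item[(b)] In all cases $\lambda$ is supported by a rational open book, whose
binding can be chosen to contain any given finite set of closed orbits.
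\end{itemize}
\end{theorem}

\begin{remarks}
(1) The exception in (a) is necessary. Divide the boundary of an irrational
ellipsoid by the scalar action of $\Z/3$. The two closed orbits represent the
same generator of $H_1=\Z/3$, so no nonempty set of closed orbits is
null-homologous.

(2) By \cite{CHHL1}, a form with exactly two closed orbits lives on $S^3$ or a
lens space, and on $S^3$ each of its orbits bounds a disc-like global surface of
section. Hence every contact form on $S^3$ is supported by an open book. This
includes every compact star-shaped energy surface in $\R^4$.

(3) Since $df(R)>0$, we have $R=\nabla f$ for a suitable metric on $Y_L$. So
every Reeb flow is an instance of circle-valued Morse theory on a link exterior,
with vanishing Novikov complex.

(4) The proof gives no bound on the genus of the pages or on the number of
binding components.
\end{remarks}

\subsection{Relation with earlier work}

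If one allows the coverings in (b) to have degrees of either sign, the pages are
called \emph{Birkhoff sections}. Hofer, Wysocki and Zehnder \cite{HWZ}
constructed supporting open books with disc pages for convex energy surfaces. For
nondegenerate forms, \cite{CDR} constructs broken book decompositions. Starting
from these, Contreras--Mazzucchelli \cite{CM} and
Colin--Dehornoy--Hryniewicz--Rechtman \cite{CDHR} obtained Birkhoff sections for
generic contact forms, with no control on signs or multiplicities.
Alves--Mazzucchelli \cite{AM} obtained them for Riemannian geodesic flows on
orientable surfaces. Sections with positive boundary were known for Anosov Reeb
flows, by Asaoka--Bonatti--Marty \cite{ABM}.

The binding of a supporting open book is a null-homologous Reeb link in the sense
of the strong Weinstein conjecture \cite{ACH}. So the proof of
Theorem~\ref{thm:main} has to pass through the existence of Birkhoff sections and
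of such links. The goal is to control the signs and the multiplicities as well.

The plan is as follows. The volume has positive linking with every
null-homologous Reeb link. We approximate the volume, in the sense of homology in
link complements, by null-homologous Reeb links with all multiplicities equal to
one. We then show that a good enough approximation links positively with all
invariant measures at once, and is therefore a binding.

Several ideas come from elsewhere. Adding positive surfaces in cohomology, and
linking with approximations to the volume, both appear in \cite{CDHR}. Colliding
point constraints are used in \cite{MS}. The passage from periodic Floer homology
to homeomorphisms, and the insertion of extra area to make a class rational,
follow Prasad \cite{P}. Lemma~\ref{lem:pA} adapts an argument of Addas-Zanata
\cite{AZ} for the torus. The linking form of section~\ref{sec:linking} is a
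version of one introduced by Ghys \cite{Gh} for flows on $S^3$.

\section{Background}\label{sec:background}

\subsection{Invariant measures}

A \emph{measure} means a finite nonnegative flow-invariant Borel measure on $Y$,
unless we say otherwise. Its mass is $|\mu|$. We write $\vol=\lambda\wedge
d\lambda$, and we identify a closed orbit $\gamma$ with the measure $dt$ along it,
so that $|\gamma|$ is the period. A \emph{weighted link} is a finite sum $\sum
c_\gamma\gamma$ with $c_\gamma>0$. It is \emph{simple} if every $c_\gamma=1$.

A measure $\mu$ lifts to an invariant measure $\tilde\mu$ on $Y_L$. Define
$[\mu]_L\in H_1(Y_L;\R)$ by
\[
\langle[\beta],[\mu]_L\rangle=\int\beta(R)\,d\tilde\mu
\]
for closed $1$-forms $\beta$. This does not depend on the lift, because the flow
on $\T_\gamma$ is the suspension of a circle diffeomorphism, which has a single
rotation number. It follows that $\mu\mapsto[\mu]_L$ is weak$^*$ continuous. For
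$y\in H^1(Y_L;\R)$ we write $y(\mu)=\langle y,[\mu]_L\rangle$, and we identify
classes with their pullbacks to $Y_{L'}$ for $L'\supset L$. We call $\mu$
\emph{null-homologous} if its class in $H_1(Y;\R)$ vanishes. Stokes' theorem gives
the action--linking formula \cite{BHS}
\begin{equation}\label{eq:AL}
y(\vol)=\sum_{\gamma\in L}y(m_\gamma)\,|\gamma|.
\end{equation}
In particular $\vol$ is null-homologous.

A class $y\in H^1(Y_L;\R)$ is \emph{positive} if $y(\mu)>0$ for all $\mu\ne0$.
This is an open condition. The next lemma is the criterion of Schwartzman and
Fried \cite{S,Fri}.

\begin{lemma}\label{lem:SF}
A positive class $y\in H^1(Y_L;\Z)$ is represented by a map $f\colon Y_L\to S^1$
with $df(R)>0$. If $y(m_\gamma)>0$, we can take $f$ to be an
orientation-preserving covering on the meridians of $\gamma$.
\end{lemma}

\begin{proof}
Represent $y$ by a closed form $\beta$ that restricts to a linear form on each
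$\T_\gamma$, and put $\beta_T=\frac1T\int_0^T(\psi^t)^*\beta\,dt$. Then
$\beta_T(R)>0$ for large $T$, since otherwise a limit of long flow segments would
give a measure with $y(\mu)\le0$. The flow carries oriented meridians to oriented
meridians, so averaging preserves the sign of $\beta$ on them.
\end{proof}

The following lemma transfers estimates from the interior of $Y_L$ to its
boundary. We write $|\sigma|$ for the duration of a flow segment $\sigma$.

\begin{lemma}\label{lem:boundary}
Let $u$ be a continuous function on $Y_L$ which has the same integral $\bar u$
against all invariant probability measures on $\T_\gamma$. Let $N$ be a
neighborhood of $\T_\gamma$ and let $c\in\R$. Suppose that for each compact
$K\subset N\setminus\T_\gamma$ there is $C_K$ with
\[
\int_\sigma u\,dt\ge c|\sigma|-C_K
\]
for all flow segments $\sigma\subset N$ with endpoints in $K$. Then $\bar u\ge c$.
\end{lemma}

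\begin{proof}
Suppose $\bar u<c'<c$. The average of $u$ over a sufficiently long fixed time is
less than $c'$ on $\T_\gamma$, and hence near $\T_\gamma$. So there is a closed
tubular neighborhood $N'\subset N$ such that $\int_\sigma u\,dt\le c'|\sigma|+C$
for all $\sigma\subset N'$. It suffices to find arbitrarily long segments in $N'$
with endpoints in a fixed compact subset of $N'\setminus\T_\gamma$.

Almost every point is recurrent in both time directions. If one such point off
$\T_\gamma$ has a half-orbit contained in $N'$, recurrence provides the segments.
Otherwise, the orbits of such points close to $\T_\gamma$ leave $N'$ in both
directions. This gives long segments with endpoints on the outer boundary of $N'$.
\end{proof}

\subsection{Input from Seiberg--Witten theory}

We use the following two theorems. The first follows from the definition of the
elementary spectral invariants and their Weyl law.

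\begin{theorem}[{Hutchings \cite[sections 3--4 and Theorem 1.19]{H2}}]
\label{thm:curves}
Let $\lambda'$ be a nondegenerate contact form on $Y$. There is a constant $C$ with
the following property. For every $\ell>0$, every cobordism-compatible almost
complex structure on the completion of $([-\ell,0]\times Y,d(e^s\lambda'))$, and any
$k\ge1$ distinct points of $[-\ell,0]\times Y$, there is a punctured holomorphic
curve through these points whose positive ends have total period at most
$C\sqrt k$.
\end{theorem}

The second is the nonvanishing of periodic Floer homology, which rests on
\cite{LT}. See also \cite[section 4]{P}.

\begin{theorem}[{Cristofaro-Gardiner--Prasad--Zhang \cite[Theorem 1.4]{CPZ}}]
\label{thm:PFH}
Let $\Phi$ be a nondegenerate area-preserving diffeomorphism of a closed connected
surface of genus $g$. Let $M$ be its mapping torus, $V$ the vertical tangent
bundle, and $\omega$ the induced closed $2$-form on $M$. Suppose that $\Gamma\in
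H_1(M;\Z)$ has degree greater than $\max(2g-2,0)$ over $S^1$, and that
$c_1(V)+2\operatorname{PD}(\Gamma)$ is a real multiple of $[\omega]$. Then $\Gamma$ is
a sum of classes of closed orbits with positive integer coefficients.
\end{theorem}

We also use that every contact form has at least two closed orbits \cite{CH}, and
at least three if $b_1(Y)>0$ \cite{CHHL1}.

\subsection{The return map}\label{sec:NT}

Suppose that $f\colon Y_L\to S^1$ satisfies $df(R)>0$ and has connected fibre $S$
with $\chi(S)<0$. The return map $\varphi\colon S\to S$ is smooth and preserves
$d\lambda$. Moreover $\varphi^*\lambda-\lambda$ is the differential of the return
time. We recall some Nielsen--Thurston theory; see \cite{HT,Bo}.

The canonical reduction system of $\varphi$ cuts $S$ into \emph{pieces}, each
periodic or pseudo-Anosov. A \emph{wall} is a reducing curve or a boundary circle of
$S$. For a wall $c$, let $q\ge1$ be minimal such that $\varphi^q$ preserves the
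oriented isotopy class of $c$, and let $\T_c$ be the torus swept out by $c$ in
$Y_L$.

Let $A_c$ be the annular cover of $\operatorname{int}S$ associated to $c$. Then
$\varphi^q$ lifts to $F\colon A_c\to A_c$, and $F$ extends to a closed annulus. (At
each end we add Nielsen's circle at infinity, or $c$ itself if $c\subset\partial S$
lies at that end.) Fix a lift of $F$ to the universal cover. We call $c$
\emph{twisted} if the two boundary rotation numbers differ, and we call the open
interval between them the \emph{range} of $c$. Rotation numbers are an affine
coordinate on the rays of positive degree in $H_1(\T_c;\R)$.

We need two standard facts.

\begin{itemize}
\item[(N1)] On the side of a periodic piece, the boundary rotation number is that of
the Seifert fibre of the suspended piece. On the side of a pseudo-Anosov piece, it
is that of the periodic orbits on the boundary of the piece. At a boundary circle in
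$\T_\gamma$, it is that of $[\gamma]_L$. A reducing curve between two periodic pieces
is twisted.
\item[(N2)] Each regular interior closed orbit of a suspended pseudo-Anosov piece is
freely homotopic in $Y_L$ to a closed Reeb orbit. Distinct regular periodic points
give distinct Nielsen classes. These orbits span the first real homology of the
suspended piece \cite{Fri}.
\end{itemize}

We call $L$ \emph{rigid} if $S$ is a single periodic piece and no wall is twisted.
In this case the classes $[\gamma]_L$ with $\gamma\in L$ lie on one rational ray.

The next lemma is the variational form of the Poincar\'e--Birkhoff theorem.

\begin{lemma}\label{lem:twist}
Let $c$ be twisted and let $r=p/k$ be a rational number in its range. Let
$P_r\subset A_c$ be the set of fixed points of $F^k$ with rotation number $r$. Then
$P_r$ is compact and nonempty. If the corresponding closed Reeb trajectories all
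have the same period, then some component of $P_r$ separates the ends of $A_c$.
\end{lemma}

\begin{proof}
Replace $F$ by $F^k$ and change the lift so that $r=0$. Choose coordinates $(x,y)$ on
the closed annulus with $x\in\R/\Z$. The displacement in $x$ is, say, positive on the
upper boundary and negative on the lower one. So there is a compact annulus
$A_0=\{|y|\le y_0\}\subset A_c$ such that the displacement has the corresponding sign
whenever a point or its image lies outside $\operatorname{int}A_0$. In particular
$P_r$ is compact.

We now make $F$ standard near the ends. Take a slightly larger annulus $A_1$, and a
compact annulus $A_2$ containing $A_1\cup F^{-1}(A_1)$. Since $F$ is exact, Moser's
theorem extends $F|_{A_2}$ to a compactly supported area-preserving diffeomorphism
$G$. The displacement of the corresponding lift of $G$ is bounded by some $D$.

Let $E$ be the time-one map of a Hamiltonian that depends only on $y$, with the
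following properties. It is the identity on $A_0$. It moves points above $A_0$ to the
right and points below $A_0$ to the left. It moves them by more than $D$ between $A_1$
and the boundary of a compact annulus $A_3$ whose interior contains the support of $G$.
Then the lift of $EG|_{A_3}$ has the same fixed points as the lift of $F$, and the two
maps agree on an annulus containing these points.

Near $\partial A_3$ the map $EG$ is an integrable twist. In action-angle coordinates
we may therefore extend it, with no new fixed points, to the time-one map of a
Hamiltonian on $T^*S^1$ which is quadratic at infinity. By Chaperon's construction
\cite{Ch}, the points of $P_r$ are then the critical points of a function on
$S^1\times\R^N$ which is quadratic at infinity. Up to a sign and a constant, the
critical values are the Reeb periods.

The two min-max values associated to $H^*(S^1)$ are critical values, so
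$P_r\ne\emptyset$. If they coincide, Lusternik--Schnirelmann theory
\cite[Proposition 2.2]{V} shows that $[dx]$ is nonzero on every neighborhood of
$P_r$. Then $P_r$ separates the ends, and hence so does one of its components.
\end{proof}

\section{A transverse fibration}\label{sec:fibration}

In this section we find a positive class on some $Y_L$. In section~\ref{sec:curves} we
construct a holomorphic curve that crosses every flow line. It may have infinite genus
and its ends need not converge. In section~\ref{sec:class} we show that it nevertheless
determines a suitable cohomology class.

\subsection{A curve crossing every flow line}\label{sec:curves}

Fix an $\R$-invariant almost complex structure $J$ on $\R\times Y$ with $J\partial_s=R$
which restricts to a $d\lambda$-compatible structure on $\ker\lambda$. On a
$J$-holomorphic curve, $ds\wedge\lambda$ and $d\lambda$ are nonnegative, and their sum is
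the area form. For a holomorphic current $C$ we consider the bounds
\begin{equation}\label{eq:bounds}
\int_Cd\lambda\le A,\qquad
\int_{C\cap\{a\le s\le b\}}ds\wedge\lambda\le(b-a)A\quad\text{for all }a<b.
\end{equation}

By Gromov compactness for currents (\cite[Proposition 3.3]{T1}, \cite[section 2.4]{H1}),
a sequence of holomorphic currents satisfying \eqref{eq:bounds} on an exhaustion of
$\R\times Y$ has a convergent subsequence. The convergence is both as currents and
locally as sets, and the limit is a proper holomorphic current satisfying
\eqref{eq:bounds}.

If $d\lambda$ vanishes on an irreducible component, then that component is open and
closed in the product of $\R$ with a flow line. By \eqref{eq:bounds} it is a
\emph{trivial cylinder} $\R\times\gamma$, and its multiplicity $m$ satisfies
$m|\gamma|\le A$.

\begin{proposition}\label{prop:curve}
There is a proper holomorphic map $(s,v)\colon\Sigma\to\R\times Y$, satisfying
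\eqref{eq:bounds} for some $A$, such that:
\begin{itemize}
\item[(a)] every intersection of $v$ with a flow line is isolated and has positive index;
\item[(b)] every flow segment of duration $1$ meets $v(\{|s|<1\})$.
\end{itemize}
\end{proposition}

\begin{proof}
\step1 Fix a nondegenerate form $\lambda'=e^h\lambda$ with $h>0$. We identify its
symplectization with that of $\lambda$, so that the cobordisms of
Theorem~\ref{thm:curves} lie below the graph of $h$. Given $n$, take $\ell$ large and
choose an almost complex structure equal to $J$ on $[-2n,0]\times Y$.

Consider a curve given by Theorem~\ref{thm:curves}. By Stokes' theorem, the integral of
$\lambda$ over its slice at height $s\in[-2n,0]$ is nondecreasing in $s$ and at most
$C\sqrt k$. After a translation, we find that any $k$ distinct points of $[-1,1]\times Y$
lie on a proper $J$-holomorphic curve in $(-n,n)\times Y$ satisfying \eqref{eq:bounds}
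with $A=C\sqrt k$.

\step2 We claim that each point $p=(0,y)$ lies on an irreducible curve which satisfies
\eqref{eq:bounds} for some $A$ and is not a trivial cylinder. If $y$ is not periodic, take
$k=1$ and let $n\to\infty$.

Suppose $y$ lies on a closed orbit $\gamma$. Choose $k$ with $k>C\sqrt k/|\gamma|$. Let $D$
be a small embedded $J$-holomorphic disc through $p$, transverse to $\R\times\gamma$. Let
$C_n$ be a curve as in Step 1 through $k$ distinct points of $D$ which tend to $p$ as
$n\to\infty$. Pass to a limit $C_\infty$.

If the claim fails, then near $p$ the current $C_\infty$ is $m(\R\times\gamma)$ with
$m|\gamma|\le C\sqrt k$, so $m<k$. Shrink $D$ so that it meets $C_\infty$ only at $p$. For
large $n$, the curve $C_n$ avoids a fixed neighborhood of $\partial D$. Integrating a Thom
form of $D$ shows that $C_n\cdot D=m$. But positivity of intersections gives $C_n\cdot
D\ge k$, a contradiction.

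\step3 The product of $\R$ with a flow segment is holomorphic, so each curve from Step 2
satisfies (a). An intersection of positive index persists under perturbation. Hence the
curve through $(0,y)$ meets, at a height $|s|<1$ and within time $\pm\frac12$, the flow
line through any point near $y$. Finitely many of these neighborhoods cover $Y$. Let
$\Sigma$ be the disjoint union of the corresponding domains.
\end{proof}

\subsection{The cohomology class}\label{sec:class}

\begin{proposition}\label{prop:fibered}
For some finite set $L$ of closed orbits there is a positive class in $H^1(Y_L;\Z)$.
\end{proposition}

\begin{proof}
\step1 Let $\Lambda\subset Y$ be the compact set of limit points of $v$ as $|s|\to\infty$.
Limits of translates of the curve by $s\to\pm\infty$ have $\int d\lambda=0$, so they
consist of trivial cylinders. Hence $\Lambda$ is a union of closed orbits of period at most
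$A$.

Choose $s_j\to\infty$ such that $\pm s_j$ are regular values and both sequences of
translates converge. Let $L\subset\Lambda$ be the finite set of orbits occurring in the two
limits. The boundary of the compact surface $\{|s|\le s_j\}$ maps into a tubular
neighborhood $N_j$ of $L$, and $N_j$ shrinks to $L$. Intersection with this surface defines
a class
\[
\theta_j\in H^1(Y\setminus N_j;\Z)=H^1(Y_L;\Z).
\]

\step2 The map $v$ is proper over $Y\setminus\Lambda$. So each loop $\ell$ in
$Y\setminus\Lambda$ has an intersection number $\ell\cdot v$, and this equals
$\theta_j(\ell)$ for large $j$. The subgroup of $H_1(Y_L)$ generated by such loops is
finitely generated. The restrictions of the $\theta_j$ to this subgroup therefore stabilize,
and for all large $j$,
\begin{equation}\label{eq:loops}
\theta_j(\ell)=\ell\cdot v\quad\text{for every loop }\ell\subset Y\setminus\Lambda.
\end{equation}

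The closed orbits in $\Lambda\setminus L$ have bounded length in $Y_L$, so they represent
finitely many homology classes. Choose one orbit in each class. For large $j$ these miss
$N_j$, and Proposition~\ref{prop:curve} gives
\begin{equation}\label{eq:short}
\theta_j(\gamma)\ge1\ge|\gamma|/A\quad\text{for every closed orbit }
\gamma\subset\Lambda\setminus L.
\end{equation}
Fix such a $j$, and represent $\theta_j$ by a closed form $\beta$ on $Y_L$.

\step3 The set $O=Y\setminus(\Lambda\cup v(\Sigma))$ is open. Each flow line outside
$\Lambda$ lies in $O$ except at a discrete set of times. By \eqref{eq:loops}, there is a
continuous function $h$ on $O$ such that
\[
\int_\sigma\beta=\sigma\cdot v+h(x')-h(x)
\]
for every path $\sigma$ in $Y\setminus\Lambda$ from $x\in O$ to $x'\in O$. If $\sigma$ is a
flow segment then $\sigma\cdot v\ge|\sigma|-1$.

For each compact $K\subset Y\setminus\Lambda$, there is a compact subset of $O$ which every
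point of $K$ reaches within time $1$. We conclude that
\begin{equation}\label{eq:segments}
\int_\sigma\beta\ge|\sigma|-C_K\quad
\text{for flow segments $\sigma$ with endpoints in $K$.}
\end{equation}

\step4 It suffices to check positivity on an ergodic probability measure $\mu$. If
$\mu(\Lambda)=0$, then recurrence, the ergodic theorem and \eqref{eq:segments} give
$\theta_j(\mu)\ge1$. Otherwise $\mu$ is carried by a closed orbit $\gamma\subset\Lambda$.

If $\gamma\notin L$, use \eqref{eq:short}. If $\gamma\in L$ is not isolated in $\Lambda$,
then $\mu$ is a weak$^*$ limit of normalized orbits in $\Lambda\setminus L$, so
\eqref{eq:short} and continuity give $\theta_j(\mu)\ge1/A$. If $\gamma\in L$ is isolated in
$\Lambda$, then \eqref{eq:segments} and Lemma~\ref{lem:boundary} give $\theta_j(\mu)\ge1$.
\end{proof}

\begin{notation}\label{not:admissible}
Let $W\subset H_1(Y;\R)$ be the span of the classes of all closed orbits. Fix a finite set
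$L_0$ carrying a primitive positive class $\theta$, and a fibration representing $\theta$ as
in Lemma~\ref{lem:SF}. We enlarge $L_0$ so that it spans $W$, and so that it has at least
three elements if that many orbits exist.

A finite set $L\supset L_0$ of closed orbits is \emph{admissible}. We fibre $Y_L$ by pulling
back the fibration of $Y_{L_0}$. When there are at least three closed orbits, the fibre has
negative Euler characteristic and section~\ref{sec:NT} applies. Note that $\theta(\mu)$ and
$|\mu|$ are comparable, uniformly in $\mu$.
\end{notation}

\section{Homology classes of closed orbits}\label{sec:homology}

The goal of this section is the following approximation result.

\begin{proposition}\label{prop:approx}
Let $\mu$ be a null-homologous measure, let $L$ be admissible, and let $\epsilon>0$. Then
there is a null-homologous weighted link $\alpha$, whose support contains $L$, such that
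$|[\alpha]_L-[\mu]_L|<\epsilon$.
\end{proposition}

In section~\ref{sec:cone} we find $\alpha$ without the requirement that it be
null-homologous. To correct its homology class, we show in
sections~\ref{sec:pA}--\ref{sec:span} that the closed orbits span $W$ with positive
coefficients.

\subsection{Approximation by closed orbits}\label{sec:cone}

\begin{lemma}\label{lem:cone}
Let $L$ be admissible, and let $\mu$ be a measure whose class in $H_1(Y;\R)$ lies in $W$.
Then $[\mu]_L$ lies in the closed convex cone generated by the classes $[\gamma]_L$ of all
closed orbits.
\end{lemma}

\begin{proof}
We may subtract the part of $\mu$ carried by closed orbits and add a small multiple of
$\vol$. Then $\mu$ induces a $\varphi$-invariant measure on the fibre $S$ which has full
support, no atoms, and no mass on $\partial S$. Since $L$ spans $W$, the class $[\mu]_L$ lies
in the image of $H_1(\partial Y_L;\R)$. Reparametrize the flow so that $df(R)=1$, and rescale
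the density of $\mu$ so that its class is unchanged.

\step1 We double $Y_L$, inserting collars. Fix $\delta>0$. On each boundary torus $\T$ there
are coordinates $(t,x)$, with $t$ given by the fibration, in which the vector field is
\[
\partial_t+(\rho+X(t,x))\partial_x,\qquad|X|\le\delta,
\]
where $\rho$ is the rotation number. (Average any fibre coordinate along the flow.) On
$\T\times[0,1]$, with last coordinate $p$, consider the suspended flow of the Hamiltonian
\[
\rho p+\chi(p)X(t,x)+h(p).
\]
Here $\chi$ vanishes and has derivative $1$ at both endpoints, and $|\chi'|\le1$. Also $h'$
vanishes at both endpoints, and $|h'|\le\delta$.

This flow agrees with the given one on both boundary tori and preserves $dt\,dx\,dp$. Its
speed in $x$ is within $2\delta$ of $\rho$, and its mean speed in $x$ is $\rho+h(1)-h(0)$.

Join two copies of $Y_L$ by these collars. We obtain a closed fibred manifold $M$ with a
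continuous flow, and a folding retraction $M\to Y_L$. Put $\mu$ on both copies of $Y_L$, and a
multiple $w\,dt\,dx\,dp$ with $0<w<\delta$ on each collar. Let $\eta\in H_1(M;\R)$ be the class
of the resulting invariant measure.

The class $\eta$ lies in the image of $H_1(\partial Y_L;\R)$. As $w$ and $h(1)-h(0)$ vary on each
collar, $\eta$ ranges over an open subset of this rational subspace. So we can arrange that
$\eta$ is rational.

\step2 The return map $\Phi$ of $M$ is a homeomorphism of a closed surface. By the Oxtoby--Ulam
theorem, we may assume that its invariant measure is a smooth area form. As in \cite{P}, $\Phi$ is
a $C^0$ limit of area-preserving diffeomorphisms $\Phi_n$. Composing with small symplectic
isotopies, we may assume that each $\Phi_n$ is nondegenerate and has exactly the class $\eta$.

The class $c_1(V)$ is even, because $M$ is parallelizable. Choose $\Gamma_0$ with
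$2\operatorname{PD}(\Gamma_0)=-c_1(V)$. For large and sufficiently divisible $j$,
Theorem~\ref{thm:PFH} expresses $\Gamma_0+j\eta$ as a positive sum of closed orbits of $\Phi_n$.
Their total degree does not depend on $n$. Passing to a subsequence, we get the same conclusion
for $\Phi$.

\step3 Divide by $j$, let $j\to\infty$, and project to $Y_L$. A closed orbit in either copy of $Y_L$
projects to a positive multiple of some $[\gamma]_L$. A closed orbit of degree $d$ in a collar
projects to within $O(\delta d)$ of such a multiple. The class $\eta$ projects to
$2[\mu]_L+O(\delta)$. Now let $\delta\to0$.
\end{proof}

Until the end of section~\ref{sec:homology}, we consider a class $z\in H^1(Y;\R)$ which is
nonnegative on every closed orbit. We will show that it vanishes on every closed orbit. We may
assume that $b_1(Y)>0$, so that section~\ref{sec:NT} applies.

By Lemma~\ref{lem:cone}, $z(\mu)\ge0$ whenever the class of $\mu$ lies in $W$. Applying this to
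$\mu$ and to $C\vol-\mu$ gives
\begin{equation}\label{eq:dominated}
z(\mu)=0\quad\text{if $\mu\le C\vol$ for some $C$ and the class of $\mu$ lies in $W$.}
\end{equation}

\subsection{Pseudo-Anosov pieces}\label{sec:pA}

\begin{lemma}\label{lem:pA}
For every admissible $L$, the class $z$ vanishes on each suspended pseudo-Anosov piece.
\end{lemma}

\begin{proof}
\step1 Suppose not. By (N2), the piece has a closed orbit with $z>0$. Using a Markov partition,
we find exponentially many periodic orbits which spend most of their time near this one, and so
also have $z>0$.

By (N2) again, $\varphi^n$ has exponentially many fixed points in distinct Nielsen classes, all
with $z>0$, for a sequence of $n\to\infty$. Points in distinct Nielsen classes are
$(n,\epsilon)$-separated for a fixed $\epsilon$. The proof of the variational principle then gives
an invariant measure of positive entropy supported in the closure of these orbits. Let $m$ be an
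ergodic measure of positive entropy supported in the same set.

The measure $m$ is hyperbolic and has no atoms. In a small part of a Pesin block, the local stable
manifolds are linearly ordered and each has measure zero. The same holds for the local unstable
manifolds. By Katok's closing lemma \cite{K}, they are approximated by local manifolds of
hyperbolic periodic points. We thus obtain a rectangle $B\cong[-3,3]^2$ in $\operatorname{int}S$,
with coordinates $(x_1,x_2)$, having the following properties (compare \cite[section 2]{BCS}).
\begin{itemize}
\item The lines $x_1=\pm2,\pm3$ lie in local stable manifolds of periodic points, and the lines
$x_2=\pm2,\pm3$ lie in local unstable manifolds of periodic points.
\item The local stable manifold of each of these periodic points crosses the local unstable manifold
of each of them transversely.
\item The open square $Q=(-1,1)^2$ has positive $m$-measure.
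\end{itemize}
In particular, some closed orbit with $z>0$ meets $Q$.

If $x$ and $\varphi^Nx$ lie in $B$, close up the flow segment between them inside $B$, and let
$[x,N]\in H_1(Y)$ be its class. This is locally constant in $x\in B\cap\varphi^{-N}B$.

\step2 We claim that for any class $z'$ which is nonnegative on all closed orbits, there is $C$ with
\begin{equation}\label{eq:deviation}
z'([x,N])\ge-C\quad\text{for all }N\ge1,\ x\in Q\cap\varphi^{-N}Q.
\end{equation}

Call a path in $B$ \emph{upper} if it joins the two vertical sides within $\{x_2>1\}$. Define
\emph{lower} paths similarly. By the inclination lemma, there is an $n$ with the following property.
Any path in $B$ from $\{|x_1|\le1\}$ to $\{|x_1|=3\}$ crosses one of the lines $x_1=\pm2$, and
therefore contains two subpaths whose images under $\varphi^n$ are an upper and a lower path.
Moreover, we can require both subpaths to pass near either one of two distinct periodic orbits at a
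fixed intermediate time.

The orbit of a point on a vertical side of $B$ is asymptotic to a closed orbit, on which $z'\ge0$. So
$z'([x,N])\ge-C_0$ if $x$ lies on a vertical side, with $C_0$ independent of $N$. The same holds if
$\varphi^Nx$ lies on a horizontal side.

Suppose that $x\in Q\cap\varphi^{-N}Q$ and that $z'([x,N])$ is very negative. Let $K$ be the set of
$x'\in B\cap\varphi^{-N}B$ with $[x',N]=[x,N]$. Then $K$ is open and closed in $B\cap\varphi^{-N}B$. It
avoids the vertical sides, and $\varphi^NK$ avoids the horizontal sides.

Let $\sigma_+$ and $\sigma_-$ be any upper and lower paths. Follow the vertical segment going up from
$\varphi^Nx$. Its preimage starts at $x$ and stays in $K$ until it leaves $B$. It must leave before the
segment reaches the top side, and it must leave through a horizontal side. So it meets $\sigma_+$ or
$\sigma_-$ at a point of $K$ whose image has $|x_1|<1$.

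Now follow that path $\sigma_\pm$ towards an endpoint. The endpoint is not in $K$, so the image under
$\varphi^N$ must leave $B$, and it leaves through a vertical side. Hence
$\varphi^N(\sigma_\pm\cap K)$ contains a path from $\{|x_1|\le1\}$ to $\{|x_1|=3\}$. Applying
$\varphi^n$, we get a new upper and lower path, in each of two ways.

Repeat this indefinitely. By compactness, the set
\[
\{x':\varphi^{j(N+n)}x'\in K\text{ for all }j\ge0\}
\]
has positive entropy for $\varphi^{N+n}$. If $z'([x,N])$ is negative enough in terms of $n$, then $z'$ is
negative on every invariant measure carried by the orbits of this set. One of these measures is ergodic
with positive entropy. By \cite{K} it is a limit of periodic measures, so some closed orbit has $z'<0$.
This contradiction proves \eqref{eq:deviation}.

\step3 Let $\mu$ be the restriction of $\vol$ to the union of the flow lines through $Q$. Let $\tau(x)$ be
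the first return time of $\varphi$ to $Q$, and let $\Psi$ be the first return map. The class of $\mu$ is
$\int_Q[x,\tau(x)]\,d\lambda$.

If $z'$ annihilates $W$, then \eqref{eq:deviation} applies to $\pm z'$. The Birkhoff sums of
$z'([x,\tau(x)])$ are then bounded, so $z'(\mu)=0$. Thus the class of $\mu$ lies in $W$, and $z(\mu)=0$ by
\eqref{eq:dominated}.

So the function $Z(x)=z([x,\tau(x)])$ has mean zero, and its Birkhoff sums $Z_j$ are bounded below by
\eqref{eq:deviation}. The function $h=\inf_{j\ge0}Z_j$ is bounded and satisfies $Z+h\circ\Psi-h\ge0$. The
left side has mean zero, so it vanishes almost everywhere. Hence the $Z_j$ are also uniformly bounded above
almost everywhere. This is impossible near a closed orbit through $Q$ with $z>0$.
\end{proof}

\subsection{Twisted walls}

We first use Lemma~\ref{lem:pA} to describe what happens to a wall when orbits are added to $L$.

\begin{lemma}\label{lem:persist}
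Let $c$ be a wall for an admissible $L$, with boundary rotation numbers $a,b$, and suppose that $z\ne0$ on
$\T_c$. Let $L'\supset L$, and let $P\subset S$ be the set where $L'\setminus L$ meets the fibre $S$ of
$Y_L$. Then the walls for $L'$ which are isotopic to $c$ in $S$ form a nonempty sequence $c_0,\dots,c_k$.

The annulus $U$ between $c_0$ and $c_k$ is invariant under $\varphi^q$ up to isotopy relative to $P$. Let
$\hat U\subset A_c$ be its essential lift. Then:
\begin{itemize}
\item[(a)] The points of $P$ between $c_{i-1}$ and $c_i$ lift to periodic points in $\hat U$ with a common
rotation number $r_i$. The boundary rotation numbers of $c_i$ are $r_i$ and $r_{i+1}$, where $r_0=a$ and
$r_{k+1}=b$.
\item[(b)] A periodic point in $A_c$ which lies over $P$, and whose rotation number is different from $a$
and $b$, lies in $\hat U$.
\end{itemize}
\end{lemma}

\begin{proof}
The \emph{filling} of a piece for $L'$ is its union with the complementary components in $S$ that are
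discs. The suspension of a piece surjects in homology onto the suspension of its filling. So by
Lemma~\ref{lem:pA}, any piece whose filling contains a curve isotopic to $c$ is periodic.

If $c\subset\partial S$, the sequence contains $c$. Otherwise $c$ belongs to the canonical reduction system
of $S$, so it is disjoint up to isotopy from every periodic curve. It therefore lies in the filling of a
piece for $L'$. An iterate of $\varphi$ is isotopic to the identity on this filling, so a canonical reducing
curve in it must be parallel to its boundary. Hence the sequence is nonempty.

The map $\varphi^q$ preserves the order of the $c_i$, so it preserves each of them. The annulus between
$c_{i-1}$ and $c_i$ is the filling of a periodic piece. Together with (N1), this gives (a).

For (b), consider the side of $c_0$ away from $U$, and suppose that it is nonempty. It is bordered by a
periodic piece. In the universal cover of $S$, a lift of an iterate of the standard form is the identity on
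the corresponding lift of this piece, and preserves each complementary region. Nonzero powers of the deck
transformation of $c$ move every point of the lifted piece, and every complementary region on this side. So
a periodic point on this side has rotation number $a$. The same argument applies to $c_k$.
\end{proof}

\begin{lemma}\label{lem:walls}
For every admissible $L$ and every twisted wall $c$, the class $z$ vanishes on $\T_c$.
\end{lemma}

\begin{proof}
Suppose not. Define the \emph{rate} of a closed orbit $\gamma$ to be $z(\gamma)/\theta(\gamma)$. For a
periodic point of $A_c$, the rate is a nonzero affine function $\bar z(r)$ of the rotation number $r$. By
Lemma~\ref{lem:twist}, $\bar z\ge0$ on the range of $c$, and so $\bar z>0$ there.

\step1 We claim that after enlarging $L$ and changing $c$, we may assume that \emph{all} periodic points of
$A_c$ have rate at least some $\delta>0$.

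This is clear if $\bar z$ is constant. Otherwise, orient $c$ so that $\bar z$ is decreasing. Let $a$ be the
smaller boundary rotation number, and fix rational numbers $u<u'$ in the range. If we add to $L$ a single
closed orbit, coming from a periodic point of $A_c$ with rotation number $r\ne a,b$, then
$r_1=\dots=r_k=r$ in Lemma~\ref{lem:persist}. This is because the rate determines the rotation number. So
the wall nearest to the end with rotation number $a$ now has boundary rotation numbers $a$ and $r$.

Adding an orbit with $r=u$, we obtain a wall with range $(a,u)$. If all periodic points in its annular
cover have rotation number at most $u'$, we are done, with $\delta=\bar z(u')$. Otherwise, add one with
rotation number $r>u'$, giving a wall with range $(a,r)$. Using Lemma~\ref{lem:twist}, add next a point
$x_1'$ of rotation number $u'$ for this wall. Then add a point $x_1$ of rotation number $u$ for the
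resulting wall. We again have a wall with range $(a,u)$, and we repeat.

Suppose that this never stops. In the original cover $A_c$ we then obtain points
$x_1',x_1,x_2',x_2,\dots$, with $x_i\in P_u$ and $x_i'\in P_{u'}$. The mapping torus $M_c$ of $F$ is
$T^2\times\R$. By construction, the orbit of each point is separated from the orbits of all earlier points
by an essential torus in $M_c$, and lies on the side of the end $a$.

Consider the intersection number of the orbit of $x_l'$ with a half-infinite annulus running from the orbit
of $x_i$ to the other end. It is zero for $i<l$. It is nonzero for $i>l$, because $u\ne u'$. But $P_u$ and
$P_{u'}$ are disjoint compact invariant sets. So we can find $i<l<j$ with $x_i$ and $x_j$ so close that
their orbits bound a thin annulus missing the orbit of $x'_l$. This contradiction proves the claim.

\step2 Let $r$ be a rational number in the range of $c$. We claim that the closed trajectories
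$\gamma,\gamma'$ through any two points of $P_r$ have the same period.

They bound a compact $2$-chain in $M_c$. Let $L'$ consist of $L$ and the orbits underlying $\gamma$ and
$\gamma'$. Intersection with the projected chain defines a class $y\in H^1(Y_{L'};\R)$. By \eqref{eq:AL},
$y(\vol)$ is the difference of the periods, up to sign. The chain avoids $\partial Y_L$, so $y(\beta)=0$
for $\beta\in L$.

Let $\beta$ be a closed orbit not in $L'$, and apply Lemma~\ref{lem:persist} to $L'\cup\{\beta\}$. If
$\beta$ meets $U$, its rate is at least $\delta$, by part (a) and Step 1. Suppose $\beta$ misses $U$. By
part (b), $\gamma$ and $\gamma'$ lie in the suspension of $\hat U$, and they bound a chain there. This
differs from the original chain by a multiple of the class of a boundary torus of that suspension. Both
miss all lifts of $\beta$, so $y(\beta)=0$.

Thus every closed orbit with $y(\beta)\ne0$ has rate at least $\delta$. Hence $|y(\beta)|\le Cz(\beta)$ for
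all closed orbits $\beta$, for some constant $C$. By Lemma~\ref{lem:cone}, $|y(\vol)|\le Cz(\vol)=0$. This
proves the claim.

\step3 By Lemma~\ref{lem:twist}, each $P_r$ now has a component separating the ends of $A_c$. Take three
values of $r$. One of the three disjoint continua, say the one in $P_{r}$, lies between the other two. Let
$O$ be the open annulus between the outer two. It is relatively compact in $A_c$ and invariant under an
iterate of $F$.

Almost every point of $O$ is recurrent and has a rotation number $r'$. If $r'\ne r$, then Franks' theorem
\cite[Corollary 2.4]{Fr1} gives periodic points in $O$ with every rational rotation number strictly between
$r$ and $r'$. In either case Step 1 gives $\bar z(r')\ge\delta$.

Let $\mu$ be the projection to $Y$ of the volume on the suspension of $O$. Then $z(\mu)>0$. Since $O$ is
relatively compact, $\mu\le C\vol$ for some $C$. The class of $\mu$ lies in the image of $H_1(\T_c;\R)$,
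which is spanned by closed orbits. This contradicts \eqref{eq:dominated}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}\label{sec:span}

Suppose that $z(\gamma_0)>0$ for some closed orbit $\gamma_0$. Let $L$ be any admissible set containing
$\gamma_0$. By Lemma~\ref{lem:pA}, a piece adjacent to $\T_{\gamma_0}$ is periodic. By
Lemma~\ref{lem:walls}, the wall there is not twisted, so $z$ is positive on the Seifert fibre of this
piece.

Every wall of the piece therefore has $z\ne0$ on its torus. Such a wall is not twisted, and it does not
border a pseudo-Anosov piece. By (N1) it is a boundary circle. Thus $L$ is rigid.

Since $L$ was arbitrary, all closed orbits have the same positive rate. By Lemma~\ref{lem:cone}, $z(\vol)$
is then a positive multiple of $\theta(\vol)$. This is absurd, as $z(\vol)=0$.

So every class that is nonnegative on all closed orbits vanishes on all of them. The convex cone generated
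by the closed orbits is therefore dense in $W$, and hence equal to $W$.

We may enlarge $L$ so that its elements generate $W$ as a cone. There is then a null-homologous weighted
link with support $L$. Lemma~\ref{lem:cone} gives a weighted link whose class in $H_1(Y_L;\R)$ is as close
as we like to $[\mu]_L$. Its class in $W$ is small, so adding small nonnegative multiples of the orbits in
$L$ makes it null-homologous. Finally, add a small multiple of the link with support $L$. \qed

\section{Proof of the main theorem}\label{sec:proof}

In section~\ref{sec:linking} we extend the linking number continuously to all measures. In
section~\ref{sec:positive} we deduce that good approximations to the volume bound positive classes. In
section~\ref{sec:simple} we arrange for these approximations to be simple links, and we conclude in
section~\ref{sec:end}.

\subsection{The linking form}\label{sec:linking}

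\begin{proposition}\label{prop:lk}
There is a bilinear function $\lk(\mu,\nu)$ on pairs of measures, jointly continuous in the weak$^*$
topology, with the following property. For each null-homologous weighted link $\alpha=\sum c_\gamma\gamma$
with support $L$, there is a class $y_\alpha\in H^1(Y_L;\R)$ such that
\[
y_\alpha(m_\gamma)=c_\gamma,\qquad\lk(\mu,\alpha)=y_\alpha(\mu)\quad\text{for all }\mu.
\]
\end{proposition}

\begin{proof}
\step1 Let $Y[2]$ be the real oriented blow-up of $Y\times Y$ along the diagonal. Choose a smooth $2$-form
$\omega$ on $Y[2]$ which has integral $\pm1$ on the boundary spheres, and whose differential is the pullback
of a sum of products of closed forms on the two factors; compare \cite{BC}. To construct it, cut off a global
angular form near the boundary. Its differential extends to a Thom form of the diagonal, which differs from a
K\"unneth representative by an exact form.

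For a null-homologous weighted link $\alpha$, integrating $\omega$ over $\alpha$ in the second variable gives
a closed $1$-form $\beta_\alpha$ on $Y\setminus L$. We choose the sign of $\omega$ so that the meridian
periods of $\beta_\alpha$ are the $c_\gamma$. Put $y_\alpha=[\beta_\alpha]$. We have
\[
\beta_\alpha(R)(x)=\int\kappa(x,x')\,d\alpha(x'),
\]
where $\kappa(x,x')$ is the value of $\omega$ on the vectors $(R,0)$ and $(0,R)$.

\step2 Near the diagonal, use coordinates $(x,w,t)$ with $x'=\psi^t(\exp_xw)$ and $w\in\ker\lambda_x$. Let
$\chi(w,t)$ be a cutoff which equals $1$ near the diagonal. For $w\ne0$ define
\[
a(x,w)=\int\chi\kappa\,dt.
\]
Let $\mathcal D$ be a small disc bundle in $\ker\lambda$, blown up along the zero section. Its inner boundary
is the circle bundle of normal directions to the flow, and carries the linearized flow with generator $X$.

We claim that $a$ extends continuously to $\mathcal D$. The vector field $(R,R)$ lifts smoothly to $Y[2]$, and
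$(0,R)=\partial_t$. So $a(x,w)$ is the integral of the smooth $1$-form $\chi\,\iota_{(R,R)}\omega$ along the
arc $t\mapsto(x,w,t)$. As $w\to0$ in a direction $e$, these arcs have bounded length in $Y[2]$. They converge
to two radial arcs, joined by the half circle from $-R$ to $R$ through $e$. This proves the claim.

The linearized flow permutes these half circles. So the boundary value of $a$ has the form
$a_0(x)+\eta(X)$, where $\eta$ is the $1$-form obtained, up to sign, by integrating $\omega$ over the half
circles. Over a closed orbit $\gamma$, the form $d\omega$ vanishes on the sphere bundle, and $\omega$ vanishes
on the two one-dimensional sections $\pm R$. Thus $\eta$ is closed on $\T_\gamma$. It follows that the
integral of $a$ against an $X$-invariant measure on $\T_\gamma$ depends only on the mass of that measure.

\step3 A measure $\nu$ induces a transverse measure $\nu_x$ on the disc at each point $x$. Consider the measure
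$d\nu_x(w)\,d\mu(x)$ on the disc bundle. It depends continuously on $(\mu,\nu)$, and it is invariant under the
local flow given by holonomy. Its restriction to the zero section is carried by countably many closed orbits,
because an atom of $\nu_x$ lies on a closed orbit. Lift it to a measure $\sigma$ on $\mathcal D$ whose boundary
part is $X$-invariant, and define
\[
\lk(\mu,\nu)=\iint(1-\chi)\kappa\,d\mu\,d\nu+\int_{\mathcal D}a\,d\sigma.
\]
By Step 2 this does not depend on the lift.

Suppose $(\mu_n,\nu_n)\to(\mu,\nu)$. The holonomy lifts smoothly to $\mathcal D$. So any limit of the
$\sigma_n$ is a lift for $(\mu,\nu)$ whose boundary part is $X$-invariant. Since $a$ is continuous, $\lk$ is
jointly continuous.

\step4 By Step 2, the function $u=\beta_\alpha(R)$ extends continuously to $Y_L$. It has a single average on
each $\T_\gamma$, and $\int u\,d\tilde\mu=\lk(\mu,\alpha)$.

Let $\beta$ be a smooth closed form on $Y_L$ in the class $y_\alpha$. Then $u-\beta(R)$ is the derivative along
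the flow of a smooth function on $Y\setminus L$. Its integrals over flow segments with endpoints in a given
compact subset of $Y\setminus L$ are therefore bounded. By recurrence, it has integral zero against every
invariant measure in the interior. By Lemma~\ref{lem:boundary}, applied with both signs, the same holds on the
boundary. Hence $\lk(\mu,\alpha)=y_\alpha(\mu)$.
\end{proof}

For two null-homologous weighted links, $\lk(\alpha,\alpha')$ is the usual linking number, where a common
component is framed by its rotation number. In particular it is symmetric.

\subsection{Positivity}\label{sec:positive}

The space of measures is separable. So we can fix admissible sets $L_1\subset L_2\subset\cdots$ such that the
null-homologous weighted links supported in $\bigcup_jL_j$ are dense among all null-homologous weighted links.

\begin{definition}
A sequence $\alpha_n$ of null-homologous weighted links \emph{approximates the volume} if
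$[\alpha_n]_{L_j}\to[\vol]_{L_j}$ for every $j$.
\end{definition}

\begin{proposition}\label{prop:positive}
Suppose that $\alpha_n$ approximates the volume. After passing to a subsequence, there are $z\in H^1(Y;\R)$ and
$c>0$ such that
\[
y_{\alpha_n}(\mu)+z(\mu)\ge c|\mu|\quad\text{for all $n$ and all measures $\mu$.}
\]
\end{proposition}

\begin{proof}
Since $\theta(\alpha_n)\to\theta(\vol)$, the masses $|\alpha_n|$ are bounded. So we may assume that
$\alpha_n\to\nu$. If $\alpha$ is a null-homologous weighted link supported in some $L_j$, then symmetry and
\eqref{eq:AL} give
\[
\lk(\alpha,\nu)=\lim_n\lk(\alpha_n,\alpha)=\lim_ny_\alpha(\alpha_n)=y_\alpha(\vol)=|\alpha|.
\]
By continuity, $\lk(\mu',\nu)=|\mu'|$ for every limit $\mu'$ of null-homologous weighted links.

Now let $\mu\ne0$ be any null-homologous measure. Apply Proposition~\ref{prop:approx} to admissible sets
containing the supports of $\alpha_1,\dots,\alpha_j$, and let $j\to\infty$. We obtain a limit $\mu'$ of
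null-homologous weighted links with $\theta(\mu')=\theta(\mu)$, and with $y_{\alpha_n}(\mu')=y_{\alpha_n}(\mu)$
for every $n$. The first identity shows that $\mu'\ne0$. Letting $n\to\infty$ in the second gives
\[
\lk(\mu,\nu)=\lk(\mu',\nu)=|\mu'|>0.
\]

Consider the compact convex set of pairs $([\mu],\lk(\mu,\nu))\in H_1(Y;\R)\times\R$, where $\mu$ ranges over the
probability measures. We have just shown that it misses $\{0\}\times(-\infty,0]$. Hence there are $z$ and $t\ge0$
with $z(\mu)+t\lk(\mu,\nu)>0$ for all $\mu\ne0$. Taking $\mu=\vol$ shows that $t>0$, so we may assume $t=1$. By
joint continuity, $\lk(\cdot,\alpha_n)\to\lk(\cdot,\nu)$ uniformly on the compact set of probability measures.
The proposition follows.
\end{proof}

\subsection{Removing the multiplicities}\label{sec:simple}

In this subsection we assume that there are at least three closed orbits.

\begin{definition}
A class $g\in H_1(Y_L;\Z)$ with $\theta(g)>0$ is \emph{abundant} if there is $e\in H_1(Y_L;\Z)$ such that, for all
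large $n$, the class $ng+e$ is represented by a closed orbit in $Y\setminus L$.
\end{definition}

\begin{lemma}\label{lem:abundant}
Suppose that $L$ is admissible and not rigid, and let $\gamma\in L$. Then the ray through $[\gamma]_L$ is a limit
of rays through abundant classes.
\end{lemma}

\begin{proof}
First let $c$ be a twisted wall. Let $g,e$ be a basis of $H_1(\T_c;\Z)$ such that the rotation number of $g$ lies
in the range. For large $n$, Lemma~\ref{lem:twist} gives a closed trajectory homotopic to $ng+e$. This element is
primitive in $\pi_1(\T_c)$. For large $n$ it is not a Seifert fibre class, so $\pi_1(\T_c)$ is its centralizer
\cite[section 2.5]{AFW}. The trajectory is therefore simple, and $g$ is abundant. Thus both endpoints of the range
are limits of abundant rays.

Next consider a periodic orbit on the boundary of a pseudo-Anosov piece. In a Markov coding it is given by a loop
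$w$. If $w'$ is a suitable other loop, then $w^nw'$ codes a regular closed orbit for all large $n$. By (N2), the
class of $w$ is abundant.

Now consider a wall in $\T_\gamma$. If it is twisted, or if it borders a pseudo-Anosov piece, we are done by (N1).
Otherwise $[\gamma]_L$ is proportional to the Seifert fibre of the adjacent periodic piece. Since $L$ is not rigid,
this piece has a wall which is twisted or which borders a pseudo-Anosov piece. Applying (N1) to that wall, we are
again done.
\end{proof}

\begin{lemma}\label{lem:infinite}
There are infinitely many closed orbits.
\end{lemma}

\begin{proof}
Otherwise let $L$ be the set of all closed orbits. There are no abundant classes, so $L$ is rigid. By
Lemma~\ref{lem:cone}, $[\vol]_L$ lies on a rational ray.

Collapse each boundary circle of $S$ to a point. We get an area-preserving homeomorphism of a closed surface whose
asymptotic cycle is rational, and which has at least three periodic points. Such a map has infinitely many periodic
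points. In genus zero this is Franks' theorem \cite{Fr2}. In positive genus it is proved in
\cite[sections 1.2--1.3]{P}, using work of Le Calvez \cite{LC}. This is a contradiction.
\end{proof}

(The lemma was proved for nondegenerate forms in \cite{CDR}, and for torsion first Chern class in \cite{CHHL2}.)

\begin{proposition}\label{prop:simple}
There are simple links $\beta_n$, null-homologous in $H_1(Y;\Z)$, and real numbers $K_n\to\infty$ such that
$\beta_n/K_n$ approximates the volume.
\end{proposition}

\begin{proof}
Fix an admissible $L$ and $\epsilon>0$. It suffices to find such a link $\beta$, and an arbitrarily large $K$, with
$[\beta/K]_L$ within $\epsilon$ of $[\vol]_L$.

Suppose first that every admissible set containing $L$ is rigid. Then the classes $[\gamma]_L$ of all closed orbits
lie on one ray. By Lemma~\ref{lem:cone}, this is the ray of $[\vol]_L$. Hence every closed orbit is torsion in
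$H_1(Y;\Z)$. By Lemma~\ref{lem:infinite}, infinitely many of them have the same torsion class. Let $\beta$ consist
of a large number of these, the number being divisible by the order of the class.

Otherwise, note that a set containing a non-rigid admissible set is again non-rigid. Indeed, if the larger set is
rigid, then its Seifert fibration extends over the added orbits, since none of their classes is meridional. Choose
$\alpha$ as in Proposition~\ref{prop:approx} for $\mu=\vol$ and $\epsilon/2$. Let $L'$ be a non-rigid admissible set
containing the support of $\alpha$.

By Lemma~\ref{lem:abundant}, we can approximate the ray of each component of $\alpha$ by the ray of an abundant class
$g_i\in H_1(Y_{L'};\Z)$. Let $e_i$ be the corresponding constant class. The images of $g_i$ and $e_i$ in $H_1(Y;\R)$
lie in $W$. The components of $\alpha$ span $W$ and satisfy a linear relation with positive coefficients. Both
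properties persist under small perturbations within $W$. So we may assume that the $g_i$ span $W$, and that there are
positive rational numbers $w_i$ such that
\[
\sum_iw_ig_i=0\ \text{ in }H_1(Y;\R),\qquad
\Big|\sum_iw_ig_i-[\alpha]_L\Big|<\epsilon/4\ \text{ in }H_1(Y_L;\R).
\]

Choose $N\ge2$ and integers $u_i$ with $N\sum e_i+\sum u_ig_i=0$ in $H_1(Y;\Z)$. Let $K$ be large and sufficiently
divisible. For each $i$, choose $N$ distinct closed orbits with classes $ng_i+e_i$, whose indices $n$ add up to
$Kw_i+u_i$. The number of ways to choose the indices tends to infinity with $K$, while the number of orbits chosen is
fixed. So we can make all of these orbits distinct.

Their union $\beta$ is a simple link. Its class in $H_1(Y;\Z)$ is $\sum Kw_ig_i=0$, and its class in $H_1(Y_L;\R)$ is
$K\sum w_ig_i+O(1)$.
\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
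(b) Enlarge $L_0$ so that it contains the given orbits. By Proposition~\ref{prop:approx}, there is a sequence
$\alpha_n$ approximating the volume whose supports contain $L_0$. By Proposition~\ref{prop:positive}, some
$y_{\alpha_n}+z$ is a positive class on $Y_L$, where $L$ is the support of $\alpha_n$. This class is positive on every
meridian. Both conditions are open, so they also hold for an integral multiple of a nearby rational class. Now apply
Lemma~\ref{lem:SF}.

(a) By \cite{CH} and our assumption, there are at least three closed orbits. Take $\beta_n$ and $K_n$ from
Proposition~\ref{prop:simple}. By Proposition~\ref{prop:positive}, after passing to a subsequence, the classes
$y_n=y_{\beta_n}+K_nz$ satisfy
\[
y_n(\mu)\ge cK_n|\mu|\quad\text{for all }\mu,
\]
and take the value $1$ on every meridian of $\beta_n$.

Since $\beta_n$ is null-homologous over $\Z$, there is an integral class taking the value $1$ on every meridian. It
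differs from $y_n$ by an element of $H^1(Y;\R)$. Reducing that element modulo $H^1(Y;\Z)$, we find an integral class
$y_n+z_n$, where the $z_n\in H^1(Y;\R)$ are bounded independently of $n$.

As $K_n\to\infty$, this integral class is positive for large $n$. It still takes the value $1$ on every meridian. By
Lemma~\ref{lem:SF}, it is represented by an open book supporting $\lambda$, with binding $\beta_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH} C Abbas, K Cieliebak, H Hofer, \emph{The Weinstein conjecture for planar contact structures in
dimension three}, Comment. Math. Helv. 80 (2005).

\bibitem{AZ} S Addas-Zanata, \emph{Uniform bounds for diffeomorphisms of the torus and a conjecture of Boyland},
J. London Math. Soc. 91 (2015).

\bibitem{AM} M Alves, M Mazzucchelli, \emph{From curve shortening to flat link stability and Birkhoff sections of
geodesic flows}, preprint (2024).

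\bibitem{ABM} M Asaoka, C Bonatti, T Marty, \emph{Oriented Birkhoff sections of Anosov flows}, J. Topol. 17 (2024).

\bibitem{AFW} M Aschenbrenner, S Friedl, H Wilton, \emph{3-manifold groups}, European Math. Soc. (2015).

\bibitem{BHS} D Bechara Senior, U Hryniewicz, P Salom\~ao, \emph{On the relation between action and linking},
J. Mod. Dyn. 17 (2021).

\bibitem{BC} R Bott, A Cattaneo, \emph{Integral invariants of 3-manifolds}, J. Differential Geom. 48 (1998).

\bibitem{Bo} P Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. 58 (1994).

\bibitem{BCS} J Buzzi, S Crovisier, O Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms},
Ann. of Math. 195 (2022).

\bibitem{Ch} M Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens},
C. R. Acad. Sci. Paris 298 (1984).

\bibitem{CDHR} V Colin, P Dehornoy, U Hryniewicz, A Rechtman, \emph{Generic properties of 3-dimensional Reeb flows:
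Birkhoff sections and entropy}, arXiv:2202.01506.

\bibitem{CDR} V Colin, P Dehornoy, A Rechtman, \emph{On the existence of supporting broken book decompositions for
contact forms in dimension 3}, Invent. Math. 231 (2023).

\bibitem{CM} G Contreras, M Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows of closed
contact 3-manifolds}, Geom. Funct. Anal. 32 (2022).

\bibitem{CHHL1} D Cristofaro-Gardiner, U Hryniewicz, M Hutchings, H Liu, \emph{Contact three-manifolds with exactly
two simple Reeb orbits}, Geom. Topol. 27 (2023).

\bibitem{CHHL2} D Cristofaro-Gardiner, U Hryniewicz, M Hutchings, H Liu, \emph{Proof of Hofer--Wysocki--Zehnder's two
or infinity conjecture}, arXiv:2310.07636.

\bibitem{CH} D Cristofaro-Gardiner, M Hutchings, \emph{From one Reeb orbit to two}, J. Differential Geom. 102 (2016).

\bibitem{CPZ} D Cristofaro-Gardiner, R Prasad, B Zhang, \emph{Periodic Floer homology and the smooth closing lemma for
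area-preserving surface diffeomorphisms}, arXiv:2110.02925.

\bibitem{Fr1} J Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988); erratum,
164 (2006).

\bibitem{Fr2} J Franks, \emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms}, Invent. Math. 108
(1992).

\bibitem{Fri} D Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem{Gh} \'E Ghys, \emph{Right-handed vector fields and the R\"ossler attractor}, Jpn. J. Math. 4 (2009).

\bibitem{Gi} E Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures},
Proc. ICM (Beijing, 2002).

\bibitem{HT} M Handel, W Thurston, \emph{New proofs of some results of Nielsen}, Adv. Math. 56 (1985).

\bibitem{HWZ} H Hofer, K Wysocki, E Zehnder, \emph{The dynamics on three-dimensional strictly convex energy surfaces},
Ann. of Math. 148 (1998).

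\bibitem{H1} M Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. 26 (2014).

\bibitem{H2} M Hutchings, \emph{Elementary spectral invariants and quantitative closing lemmas for contact
three-manifolds}, arXiv:2208.01767.

\bibitem{HL} M Hutchings, Y-J Lee, \emph{Circle-valued Morse theory and Reidemeister torsion}, Geom. Topol. 3 (1999).

\bibitem{K} A Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51
(1980).

\bibitem{LC} P Le Calvez, \emph{Conservative surface homeomorphisms with finitely many periodic points},
arXiv:2008.00306.

\bibitem{LT} Y-J Lee, C\,H Taubes, \emph{Periodic Floer homology and Seiberg--Witten--Floer cohomology},
J. Symplectic Geom. 10 (2012).

\bibitem{MS} D McDuff, K Siegel, \emph{Counting curves with local tangency constraints}, J. Topol. 14 (2021).

\bibitem{P} R Prasad, \emph{Periodic points of rational area-preserving homeomorphisms}, arXiv:2305.05876.

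\bibitem{S} S Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).

\bibitem{T1} C\,H Taubes, \emph{The structure of pseudo-holomorphic subvarieties for a degenerate almost complex
structure and symplectic form on $S^1\times B^3$}, Geom. Topol. 2 (1998).

\bibitem{T2} C\,H Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I}, Geom. Topol. 14
(2010).

\bibitem{V} C Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).

\end{thebibliography}

\end{document}
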